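# Recomputation for Pushdown Automata: Deterministic Context-Free Languages in o(log² n) Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every deterministic context-free language can be recognized in space $O(\log^2 n/\log\log n)$. To our knowledge, this is the first asymptotic improvement on the $O(\log^2 n)$ bound proved by Lewis, Stearns and Hartmanis in 1965.

More generally, a deterministic machine with a pushdown stack, work space $s$ and running time $T$ can be simulated without the stack in space $O(s+s\log T/\log s)$. We turn the run into a recursion of logarithmic depth and store only one frame for every $\Theta(\log s)$ levels. The missing frames are recomputed in three shared registers, using the interpolation method of Cook and Mertz.

It follows that LogDCFL, the class decided by deterministic multi-head pushdown automata in polynomial time, is strictly contained in $\mathrm{DSpace}(\log^2 n)$. The same space bound holds for bounded queries to deterministic unary logic programs.

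**Index Terms.** Space Complexity, Pushdown Automata, Deterministic Context-Free Languages, Catalytic Computation, Logic Programming, Implicit Complexity.

## I. Introduction

A basic question of complexity theory is how much ordinary memory it takes to replace a stack. In programming terms, it asks for the cost of removing recursion.

Multi-head automata give this question a sharp form. In the deterministic case they decide the languages of Logspace, and with a stack they decide those of Ptime [1]. Aubert, Bagnol and Seiller [2] found the same divide in implicit complexity. Balanced logic programs capture logarithmic space [3], and adding a unary term that serves as a stack yields polynomial time. A run may then be exponentially long, and memoization replaces it by a table of polynomial size.

When the run itself has polynomial length, much less memory suffices. The deterministic automata with this property decide exactly the class LogDCFL of languages that reduce in logarithmic space to a deterministic context-free language [4]. This is also the class decided in logarithmic time by parallel machines in which each memory cell has a single writer [5].

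Lewis, Stearns and Hartmanis [6] recognized all context-free languages in space $O(\log^2 n)$. In the deterministic case, S. A. Cook [7] achieved that space together with polynomial time, and the time bound was later improved [8]. Harju [9] obtained space $O(s\log T)$ for pushdown machines with work space $s$ and running time $T$. These simulations keep logarithmically many checkpoints, each written out in full. For uninterpreted recursive programs, pebbling arguments show that many stored values are needed [10].

The tree evaluation problem was proposed as a member of LogDCFL for which such arguments might give a true space lower bound [11]. J. Cook and Mertz [12] then solved it in space $O(\log n\log\log n)$, which led to Williams's simulation of time $T$ in space $O(\sqrt{T\log T})$ [13]. However, tree evaluation is not known to be complete for LogDCFL. Its recursive calls are independent, whereas a pushdown machine chooses each call from the results of earlier ones. By a different method, Allender and Lange [14] obtained space $O(\log^2 n/\log\log n)$ for another part of LogDCFL, reach-unambiguous logarithmic space. We know of no earlier $o(\log^2 n)$ bound for the whole class.

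Our main result is that a deterministic pushdown machine with work space $s\ge\log n$ and running time $T$ can be simulated in space
$$O\!\left(s+\frac{s\log T}{\log s}\right).$$
In particular,
$$\mathrm{LogDCFL}\subseteq\mathrm{DSpace}\!\left(\frac{\log^2 n}{\log\log n}\right)\subsetneq\mathrm{DSpace}(\log^2 n).$$

The proof first rewrites the run as a recursion of depth $O(\log T)$, with frames of $O(s)$ bits and a constant number of calls per frame. This step is a variant of classical constructions [5], [7], [8].

The new step is a general way of evaluating such a recursion. We unfold $\Theta(\log s)$ levels into a small circuit, and treat the calls to deeper levels as gates. This circuit is evaluated by the Cook–Mertz procedure, which works in registers that already hold other data. That procedure needs the polynomial extension of each gate, and for a recursive gate we compute it by making the call on every possible argument. All the nested evaluations share the same three registers. As a result, $\Theta(\log s)$ levels cost only a constant times as much space as one level did.

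The simulation takes quasi-polynomial time on LogDCFL, and it leaves open whether LogDCFL equals Logspace.

### A. Outline of the paper

Section II introduces pushdown systems and recursive programs. Section III translates the former into the latter by doubling shortcuts. Section IV presents the recomputation technique and derives the space bounds. Section V states the result in terms of unary logic programming.

## II. Stacks and Recursion

### A. Automata and Graded Systems

Logarithms are in base $2$. The input word is written $W$ and its length $n$. Space bounds $s$ are space-constructible and satisfy $s(n)\ge\max(2,\log n)$. Time bounds need not be constructible.

**Definition II.1 (automaton).** An *automaton* is a deterministic Turing machine with a two-way read-only input tape, a work tape and a pushdown stack. It works in *space $s$ and time $T$* if, on every input of length $n$, it halts within $T(n)$ steps and visits at most $s(n)$ work cells. The stack is not counted in the space.

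These are the deterministic auxiliary pushdown automata of [1]. A deterministic multi-head pushdown automaton is simulated by one of them in space $O(\log n)$, with time multiplied by a polynomial in $n$.

**Theorem II.2 (Sudborough [4]).** *A language is in* LogDCFL *if and only if some automaton decides it in space $O(\log n)$ and polynomial time.*

It will be convenient to fix the input and to gather everything except the stack into a state.

**Definition II.3 (graded system).** A *graded system* has a finite set $Q$ of states, a finite stack alphabet $\Gamma$, and a *height* $|q|\in\mathbb N$ for each state $q$. Its configurations are the pairs $(q,\sigma)\in Q\times\Gamma^*$, with the top of the stack on the right. Each state $q$ is of exactly one of three kinds:

- *internal:* $(q,\sigma)\to(q',\sigma)$, for a fixed $q'$ with $|q'|=|q|$;
- *push:* $(q,\sigma)\to(q',\sigma\gamma)$, for fixed $q'$ and $\gamma$ with $|q'|=|q|+1$;
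- *pop:* $(q,\sigma\gamma)\to(q'_\gamma,\sigma)$ for every $\gamma\in\Gamma$, with $|q'_\gamma|=|q|-1$.

A configuration $(q,\varepsilon)$ where $q$ is a pop state is *blocked*. Every other configuration has exactly one successor. A *run* is a finite sequence of consecutive configurations, possibly with zero steps.

**Remark II.4 (lifting).** Along a run, the height of the state minus the length of the stack is constant. Placing a fixed word under all the stacks of a run gives another run, called its *lift* by that word.

Conversely, suppose that a run passes through $(z,\sigma)$ and that $z$ is a *lowest* state of the run, meaning one of least height. Then no stack of the run is shorter than $\sigma$, so $\sigma$ is a prefix of all of them. The part of the run that starts at this configuration is the lift by $\sigma$ of a run from $(z,\varepsilon)$.

**Lemma II.5 (normal form).** *Let $M$ work in space $s$ and time $T$. To each input $W$ one can associate a graded system over a fixed stack alphabet, and a state $q_0$, such that:*

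1. *States are strings of $O(s)$ bits. Membership in $Q$, the state $q_0$, and the height, kind and rule of any state are computable from $W$ in space $O(s)$.*
2. *No run from $(q_0,\varepsilon)$ is blocked. After $O(T)$ steps the system reaches a recognizable* final *state, which is its own successor and records the verdict of $M$.*

*Proof* ▸ We may assume that the stack of $M$ has a bottom marker that is never erased. Record the control state, the work tape and the head positions in a state. Split each move of $M$ into a pop, which reads the top symbol, and a bounded number of pushes. Add initial steps that push the initial stack. Turn the halting states, and the states that would exceed the space bound, into internal loops. This gives rules of the three kinds on a set $Q_0$ of $K=2^{O(s)}$ states, so far without heights.

The stack of the computation on $W$ never reaches length $K$. Suppose that it did at time $t$. For each $d=0,\dots,K$, take the last time up to $t$ at which the length is $d$. These times increase with $d$, and two of them show the same state $q$. The steps between these two give a run from $(q,\varepsilon)$ to $(q,\sigma)$ with $\sigma\ne\varepsilon$. This run repeats forever on a growing stack, contradicting the halting of $M$.

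Now take $Q=Q_0\times\{0,\dots,K\}$, and let the second component be the height. It is initially $0$ and is updated by the rules. A state whose rule would take it out of range is made an internal loop, which does not affect the computation on $W$. ◂

### B. Recursive Programs

**Definition II.6 (recursive program).** Let $D=\{0,1\}^w$. A *recursive program* of *width* $w$ and *branching* $b\ge1$ consists of total maps
$$\mathtt{base},\ \mathtt{init},\ \mathtt{arg},\ \mathtt{out}:D\to D,\qquad \mathtt{next}:D^2\to D.$$
It defines functions $F_i:D\to D$ by $F_0=\mathtt{base}$ and $F_{i+1}(u)=\mathtt{out}(u_b)$, where
$$u_0=\mathtt{init}(u),\qquad u_{j+1}=\mathtt{next}\bigl(u_j,\,F_i(\mathtt{arg}(u_j))\bigr).$$

A family of such programs, indexed by inputs $W$, is *uniform* if $b$ is fixed, $w=w(n)$ is a space bound, and the five maps are computable from $W$ and their arguments in space $O(w)$.

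Any terminating procedure with $O(w)$ bits of local memory that makes at most $b$ recursive calls can be written in this form, with width $O(w)$. The word $u_j$ holds the local memory, including the program counter, just before a call. If there are fewer than $b$ calls, we add calls whose results are ignored.

**Example II.7.** Consider the recursion
$$F_{i+1}(u)=g\bigl(u,\,F_i(g(u,F_i(u)))\bigr).$$
The usual evaluation of $F_h$ stores one argument per level, which takes $hw$ bits. Unfolding the recursion completely does not give a shallow tree. It gives a circuit in which $2^h$ applications of $F_0$ lie on a single path. The Cook–Mertz procedure uses space at least proportional to the depth, so it cannot usefully be applied to this circuit as a whole.

## III. From Pushdown Automata to Recursive Programs

We fix a graded system. Our aim is to advance by $2^{i+1}$ steps using a constant number of shortcuts that each advance by $2^i$ steps. The idea is that of the simulations in [5], [7], [8], and is close to the saturation of [2]. We give a full proof of the version we need, which uses no time counters.

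### A. Shortcuts

**Definition III.1 (complete run).** A run is *$i$-complete* if it has at least $2^i$ steps or ends in a blocked configuration.

A run that has an $i$-complete prefix is itself $i$-complete.

A stack may be too long to write down. We shall name it by the state from which it was built and the height at which it is cut.

**Definition III.2 (shortcuts).** *Shortcuts of level $i$* are maps $A_i,\sigma_i,B_i$ with the two properties below.

**(S1)** For every $x\in Q$, there is an $i$-complete run from $(x,\varepsilon)$ to $(A_i(x),\sigma_i(x))$.

The word $\sigma_i(x)$ therefore has length $|A_i(x)|-|x|$. We call $(x,y)$ an *$i$-pair* if $|x|\le|y|\le|A_i(x)|$. For such a pair, $\sigma_i[x,y]$ is the prefix of $\sigma_i(x)$ of length $|y|-|x|$.

**(S2)** For every $i$-pair $(x,y)$, the state $z=B_i(x,y)$ satisfies $|x|\le|z|\le|y|$, and there is an $i$-complete run
$$\text{from }\ (y,\sigma_i[x,y])\ \text{ to }\ \bigl(A_i(z),\ \sigma_i[x,z]\,\sigma_i(z)\bigr)$$
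in which $z$ occurs as a lowest state.

We write $J_i(x,y)=(z,A_i(z))$.

Note that $(x,x)$ is always an $i$-pair, with $\sigma_i[x,x]=\varepsilon$. Only $J_i$ will be computed. The words $\sigma_i(x)$ serve in the proofs.

**Lemma III.3 (level zero).** *There are shortcuts of level $0$ such that $J_0$ is computed by inspecting the rules of at most three states.*

*Proof* ▸ If $x$ is a pop state, let $(A_0(x),\sigma_0(x))=(x,\varepsilon)$, which is blocked. Otherwise let it be the successor of $(x,\varepsilon)$. This gives (S1).

Let $(x,y)$ be a $0$-pair. If $y$ is a pop state and $|y|>|x|$, then $\sigma_0[x,y]$ is the single symbol pushed by $x$. Let $z$ be the state reached from $y$ by popping it. This step, followed by the run given by (S1) for $z$, proves (S2).

Otherwise let $z=y$, and lift the run given by (S1) for $y$ by $\sigma_0[x,y]$. If $y$ is not a pop state, this run has one step. If $y$ is a pop state, then $|y|=|x|$ and the configuration is blocked. ◂

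### B. Doubling

Suppose that shortcuts of level $i$ are given.

**Definition III.4 (chain).** A *chain* with $m\ge1$ *links* is a sequence $(x_1,\dots,x_{m+1})$ in which every $(x_j,x_{j+1})$ is an $i$-pair. It *denotes* the configuration
$$\bigl(x_{m+1},\ \sigma_i[x_1,x_2]\cdots\sigma_i[x_m,x_{m+1}]\bigr).$$

The procedure $\mathrm{Advance}$ takes a chain and repeats the following *move*. Writing the current chain as $(x_1,\dots,x_{m+1})$, it computes $(z,y')=J_i(x_m,x_{m+1})$ and distinguishes three cases.

1. If $y'$ is not a pop state, or if $|y'|>|x_m|$, the chain becomes $(x_1,\dots,x_m,z,y')$. We call this move *long*.
2. Otherwise, if $m>1$, the chain becomes $(x_1,\dots,x_{m-1},y')$.
3. Otherwise the chain becomes $(x_1,y')$ and the procedure stops.

The procedure also stops after its second long move. It returns the final chain, together with the first of the states $z$ of least height that it computed.

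**Lemma III.5 (advancing).** *Started on a chain with $m$ links,* $\mathrm{Advance}$ *makes at most $m+2$ moves. The sequences it builds are chains with at most $m+2$ links and with the same first state. There is an $(i+1)$-complete run from the configuration denoted by the initial chain to the one denoted by the final chain, and the returned state is a lowest state of this run.*

*Proof* ▸ Consider one move. Take the run given by (S2) for the last link, and lift it by the stack denoted by the other links. It starts in the configuration denoted by the current chain. We check that it ends in the one denoted by the new chain.

In case 1, both $(x_m,z)$ and $(z,y')$ are $i$-pairs, and $\sigma_i[z,y']=\sigma_i(z)$, as required. Moreover, the run before lifting does not end in a blocked configuration, so it has at least $2^i$ steps.

In cases 2 and 3 we have $|x_m|=|z|=|y'|$, so $\sigma_i[x_m,z]\,\sigma_i(z)$ is empty. In case 2, $(x_{m-1},y')$ is an $i$-pair and $\sigma_i[x_{m-1},y']=\sigma_i[x_{m-1},x_m]$. In case 3 the new chain denotes the blocked configuration $(y',\varepsilon)$.

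Concatenate the runs of all the moves. The result either ends in a blocked configuration or contains two long moves, so it is $(i+1)$-complete. Each computed $z$ is a lowest state of its own part, so the returned state is a lowest state of the whole.

The moves before the last one include at most one long move and no move of case 3. A long move adds a link, a move of case 2 removes one, and at least one link always remains. Hence they include at most $m$ moves of case 2. The bounds follow. ◂

**Proposition III.6 (doubling).** *There are shortcuts of level $i+1$ such that $J_{i+1}$ is computed, on $(i+1)$-pairs, by a procedure that makes at most $11$ calls to $J_i$, all on $i$-pairs. The procedure stores a bounded number of states and does not depend on $i$.*

*Proof* ▸ Let $c(x)$ be the chain returned by $\mathrm{Advance}$ on $(x,x)$. Define $(A_{i+1}(x),\sigma_{i+1}(x))$ as the configuration it denotes. Lemma III.5 gives (S1). It also shows that $c(x)$ has at most three links and is computed with at most three calls.

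Let $(x,y)$ be an $(i+1)$-pair, and write $c(x)=(x_1,\dots,x_{m+1})$. Thus $x_1=x$ and $x_{m+1}=A_{i+1}(x)$. Take the least $j\ge1$ such that $|y|\le|x_{j+1}|$. Then $|x_j|\le|y|$, and $(x_1,\dots,x_j,y)$ is a chain that denotes $(y,\sigma_{i+1}[x,y])$. Run $\mathrm{Advance}$ on this chain, and define $z=B_{i+1}(x,y)$ as the returned state.

To prove (S2), let $\alpha$ be the $(i+1)$-complete run given by Lemma III.5. The state $z$ is a lowest state of $\alpha$, so $|x|\le|z|\le|y|$. Split $\alpha$ into $\alpha_1\alpha_2$ at an occurrence of $z$. By Remark II.4, the stack at that point is $\sigma_{i+1}[x,z]$, and $\alpha_2$ is the lift by this word of a run from $(z,\varepsilon)$.

Let $\beta$ be the run given by (S1) for $z$ at level $i+1$, and let $\beta'$ be its lift by $\sigma_{i+1}[x,z]$. The run $\alpha_1\beta'$ has the endpoints required by (S2), and $z$ is a lowest state of it. If $\beta$ has at least $2^{i+1}$ steps, then $\alpha_1\beta'$ is $(i+1)$-complete. Otherwise $\beta$ ends in a blocked configuration, so by determinism every run from $(z,\varepsilon)$ is a prefix of $\beta$. Then $\alpha$ is a prefix of $\alpha_1\beta'$, which is again $(i+1)$-complete.

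Computing $J_{i+1}(x,y)$ takes at most three calls for $c(x)$, five for $z$, and three for $c(z)$, whose last state is $A_{i+1}(z)$. ◂

**Corollary III.7 (automata as programs).** *For the systems of Lemma II.5, there is a uniform family of recursive programs of width $\Theta(s)$ and branching $11$ such that, for every $i$, the function $F_i$ agrees with $J_i$ on the codes of $i$-pairs.*

*Proof* ▸ Use Lemma III.3 for $\mathtt{base}$ and the procedure of Proposition III.6 for the recursive step. To obtain total maps, return a default value whenever an instruction cannot be carried out or a twelfth call is requested. Between calls, the procedure only copies states and inspects their heights, kinds and rules, which takes space $O(s)$. Agreement on $i$-pairs follows by induction on $i$. ◂

## IV. Recursion Removal and Space Bounds

### A. The Recomputation Technique

We fix a uniform family of recursive programs of width $w$ and branching $b$.

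Our evaluator adds its results to registers whose initial contents are arbitrary. This discipline comes from Ben-Or and Cleve [15] and from catalytic computation [16]. The interpolation identity below, and the way it is applied to a gate, are due to Cook and Mertz [12]. Our presentation of them, including the grouping of bits into digits, follows Goldreich [17].

**Notation IV.1 (digits and extensions).** Put
$$a=\lceil\log w\rceil,\qquad m=\lceil w/a\rceil,\qquad H=\{0,\dots,2^a-1\}.$$
We identify $D$ with $H^m$ by adding padding bits, which the maps ignore in their arguments and set to zero in their results.

By Bertrand's postulate there is a prime $p$ with $2m2^a<p\le4m2^a$. We regard $H$ as a subset of the field $\mathbb F=\mathbb Z/p\mathbb Z$. An element of $\mathbb F$ takes $O(\log w)$ bits, and an element of $\mathbb F^m$ takes $O(w)$ bits.

For $e\in\{1,2\}$, $y\in H^{em}$ and $r\in\mathbb F^{em}$, let
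$$\chi_y(r)=\prod_{j=1}^{em}\ \prod_{d\in H\setminus\{y_j\}}\frac{r_j-d}{y_j-d}.$$
The *extension* of a map $f:D^e\to D$ is
$$\widehat f(r)=\sum_{y\in D^e}\chi_y(r)\,f(y)\ \in\ \mathbb F^m.$$

On $D^e$, the polynomial $\chi_y$ is the indicator of $y$, so $\widehat f$ agrees with $f$. Each coordinate of $\widehat f$ has total degree at most $2m(2^a-1)\le p-2$.

**Lemma IV.2 (interpolation [12]).** *For all $v\in D^e$ and $r\in\mathbb F^{em}$,*
$$\sum_{\lambda\in\mathbb F\setminus\{0\}}\widehat f(\lambda r+v)=-f(v).$$

*Proof* ▸ Each coordinate of $\widehat f(\lambda r+v)$ is a polynomial in $\lambda$ of degree at most $p-2$. Its constant term is the corresponding coordinate of $f(v)$. The sum of $\lambda^j$ over the nonzero $\lambda$ is $-1$ for $j=0$, and $0$ for $1\le j\le p-2$. ◂

We next unfold a few levels of the recursion.

**Definition IV.3 (circuit).** A *circuit* is a finite sequence of gates, the first being the input and the last the output. Each gate other than the input has a label among $\mathtt{init}$, $\mathtt{arg}$, $\mathtt{out}$, $\mathtt{next}$ and $\mathtt{rec}$. It has two earlier gates as predecessors if its label is $\mathtt{next}$, and one otherwise. Given an input value and a map $D\to D$ interpreting $\mathtt{rec}$, every gate has a value in $D$.

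**Lemma IV.4 (unfolding).** *For every $j$ there is a circuit $C_j$, with at most $(5b)^j$ gates besides the input, that computes $F_{i+j}$ whenever $\mathtt{rec}$ is interpreted as $F_i$.*

*Proof* ▸ The circuit $C_0$ applies one $\mathtt{rec}$ gate to its input. To build $C_{j+1}$, follow Definition II.6, with a copy of $C_j$ in place of each of the $b$ calls. If $C_j$ has $\ell\ge1$ gates besides the input, then $C_{j+1}$ has $2+b(\ell+2)\le5b\ell$. ◂

We choose
$$k=\max\left(1,\left\lfloor\frac{\log w}{2\log(5b)}\right\rfloor\right).$$
Then $k=\Theta(\log w)$. For $j\le k$, the circuit $C_j$ has $O(\sqrt w)$ gates, so it can be built and stored in space $O(\sqrt w\log w)$, which is $O(w)$.

The evaluator has three global registers $R_1,R_2,R_3\in\mathbb F^m$ and two mutually recursive procedures. In both, $t\in\{1,2,3\}$ names a target register and $\mu\in\mathbb F$ is a coefficient.

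**Procedure $\mathrm{Call}(i,u,t,\mu)$.** The argument $u\in D$ is written out explicitly.

- If $i=0$, add $\mu\cdot\mathtt{base}(u)$ to $R_t$.
- Otherwise put $j=\min(i,k)$, build $C_j$, and execute $\mathrm{Gate}(g,t,\mu)$ on its output gate $g$.

**Procedure $\mathrm{Gate}(g,t,\mu)$.** Here $i$, $u$, $j$ and $C_j$ are those of the innermost active $\mathrm{Call}$. They are not copied.

If $g$ is the input, add $\mu u$ to $R_t$. Otherwise let $g_1,\dots,g_e$ be the predecessors of $g$, and let $t_1,\dots,t_e$ be the first $e$ register names other than $t$. For each $\lambda\in\mathbb F\setminus\{0\}$, perform these three steps.

1. For $c=1,\dots,e$: multiply $R_{t_c}$ by $\lambda$, then execute $\mathrm{Gate}(g_c,t_c,1)$.
2. For each $y\in D^e$: compute $\nu=-\mu\,\chi_y(R_{t_1},\dots,R_{t_e})$. If $g$ is labelled $\mathtt{rec}$, execute $\mathrm{Call}(i-j,y,t,\nu)$. If it has another label $f$, add $\nu f(y)$ to $R_t$.
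3. For $c=1,\dots,e$: execute $\mathrm{Gate}(g_c,t_c,-1)$, then multiply $R_{t_c}$ by $\lambda^{-1}$.

**Lemma IV.5 (correctness).** *Whatever the initial contents of the registers, $\mathrm{Call}(i,u,t,\mu)$ terminates. Its effect is to add $\mu F_i(u)$ to $R_t$ and to leave the other two registers unchanged.*

*Proof* ▸ We argue by induction on $i$, the case $i=0$ being immediate. Let $i>0$. Write $v(g)$ for the value of the gate $g$ of $C_j$ when the input is $u$ and $\mathtt{rec}$ is $F_{i-j}$. By a second induction, on the position of $g$, we show that $\mathrm{Gate}(g,t,\mu)$ terminates, adds $\mu v(g)$ to $R_t$, and preserves the other registers, whatever their contents.

This is clear for the input gate. For another gate, let $f$ be the map that interprets its label. Let $r$ be the initial value of $(R_{t_1},\dots,R_{t_e})$, and let $v=(v(g_1),\dots,v(g_e))$.

Consider an iteration that starts with $r$ in these registers. By the second induction hypothesis, step 1 changes them to $\lambda r+v$ and has no other effect.

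In step 2, each $y$ adds $\nu f(y)$ to $R_t$ and preserves the other registers. For a $\mathtt{rec}$ gate this is the first induction hypothesis, since $i-j<i$. All the coefficients $\nu$ are therefore computed at the same point $\lambda r+v$, and step 2 adds $-\mu\widehat f(\lambda r+v)$ to $R_t$.

Step 3 restores $r$ and has no other effect. By Lemma IV.2, the iterations together add
$$-\mu\sum_{\lambda\ne0}\widehat f(\lambda r+v)=\mu f(v)=\mu\,v(g)$$
to $R_t$. This completes the second induction. By Lemma IV.4, the output gate has value $F_i(u)$. ◂

**Remark IV.6.** Step 2 makes recursive calls on arguments that never occur in the original computation. Their results cancel. We only need each of them to return a fixed value, which is why Definition II.6 requires total maps.

**Theorem IV.7 (recursion removal).** *For a uniform family of recursive programs of width $w$, the value $F_h(u)$ is computable from $W$, $h$ and $u$ in space*
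$$O\!\left(w+\frac{hw}{\log w}\right).$$

*Proof* ▸ Find $p$ by trial division, set the registers to zero, and execute $\mathrm{Call}(h,u,1,1)$. By Lemma IV.5, the register $R_1$ then holds $F_h(u)$. We keep the frames of all active procedures on the work tape, and count the space in three parts.

*Shared storage.* The registers take $O(w)$ bits. The five maps, the polynomials $\chi_y$ and the field operations are computed in one scratch area of $O(w)$ bits, whose contents are never needed across a recursive call. The current level $i$ is a single global counter of $O(\log(h+2))$ bits. It is decreased by $j$ before a nested $\mathrm{Call}$ and restored afterwards.

*Frames of* $\mathrm{Call}$. A nested $\mathrm{Call}$ lowers the level by $k$ or brings it to $0$. So at most $\lceil h/k\rceil+1$ of these frames are active. Each holds $u$, $t$, $\mu$, $j$ and $C_j$, in $O(w)$ bits.

*Frames of* $\mathrm{Gate}$. The active frames that belong to one $\mathrm{Call}$ follow a path in $C_j$, so there are $O(\sqrt w)$ of them. All but the innermost are suspended in step 1 or step 3. Such a frame holds only $g$, $t$, $\mu$, $\lambda$, $c$ and a program counter, in $O(\log w)$ bits. The innermost may be in step 2, where it also holds $y$, in $O(w)$ bits. Together they take $O(\sqrt w\log w+w)=O(w)$ bits.

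The total is $O(w(1+h/k))$, and $k=\Theta(\log w)$. ◂

### B. Pushdown Automata in Small Space

**Theorem IV.8 (removing the stack).** *A language decided by an automaton in space $s$ and time $T$ is decided by a deterministic Turing machine in space*
$$O\!\left(s+\frac{s\log T}{\log s}\right).$$

*Proof* ▸ Take the system of Lemma II.5 and the program of Corollary III.7. For $h=0,1,2,\dots$, compute $J_h(q_0,q_0)$ by Theorem IV.7, reusing the same space. Stop as soon as its second component is a final state, and give the verdict that this state records.

By (S2), this component is the last state of an $h$-complete run from $(q_0,\varepsilon)$. So the verdict is that of the automaton. Since the run is not blocked, it has at least $2^h$ steps, and the search stops for some $h\le\log T+O(1)$. The bound follows from $w=\Theta(s)$. ◂

**Corollary IV.9 (deterministic context-free languages).** *Every language in* LogDCFL, *and in particular every deterministic context-free language, is in* $\mathrm{DSpace}(\log^2 n/\log\log n)$.

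*Proof* ▸ Apply Theorems II.2 and IV.8, with $s=\Theta(\log n)$ and $\log T=O(\log n)$. ◂

The space hierarchy theorem [18] provides a language $L$ in $\mathrm{DSpace}(\log^2 n)$ that no deterministic Turing machine decides in space $o(\log^2 n)$.

**Corollary IV.10 (separation).** *The inclusion* $\mathrm{LogDCFL}\subseteq\mathrm{DSpace}(\log^2 n)$ *is strict. More precisely, if an automaton decides $L$ in space $O(\log n)$ and time $T$, then for some $c>0$ we have $T(n)\ge n^{c\log\log n}$ for infinitely many $n$.*

*Proof* ▸ Otherwise $\log T=o(\log n\log\log n)$, and Theorem IV.8 decides $L$ in space $o(\log^2 n)$. ◂

## V. Unary Logic Programming

We now return to the logic programs of [2]. A *unary flow* is a rule $\tau(x)\leftharpoonup\sigma(x)$, where $\tau$ and $\sigma$ are sequences of unary function symbols. It rewrites a closed term $\sigma(t)$ into $\tau(t)$, at the root only, and $\sigma$ is its *body*. A *unary query* consists of a finite set of closed unary terms called data, a finite set of unary flows called the program, and a closed unary goal. It succeeds if some datum rewrites to the goal. Deciding success is Ptime-complete [2].

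**Definition V.1 (bounded deterministic query).** A program is *deterministic* if the body of no flow is a prefix of the body of another. An instance of *BQuery* is a unary query with a deterministic program, together with an integer $T$ written in unary. It is accepted if some datum rewrites to the goal in at most $T$ steps.

**Theorem V.2 (bounded queries).** BQuery *is* LogDCFL*-complete under logarithmic-space reductions. Hence its instances of length $N$ are decided in space $O(\log^2 N/\log\log N)$.*

*Proof* ▸ For membership, an automaton tries each datum in turn and counts the rewriting steps on its work tape. It keeps the current term on its stack, root on top, coding each symbol by the position of its first occurrence in the input.

To compare the term with the goal or with a body, it pops symbols as long as they match, and counts them. After a mismatch it restores the stack, reading the matched part from the input. When a body matches, it pushes the other side of that flow. At most one flow applies, so this follows the unique derivation, in logarithmic work space and polynomial time.

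For hardness, take an automaton given by Theorem II.2 and its system from Lemma II.5, which has polynomially many states. Regard states and stack symbols as distinct unary function symbols. Represent $(q,\gamma_1\cdots\gamma_r)$ by the term $q(\gamma_r(\cdots\gamma_1(\star)\cdots))$, where $\star$ is a constant. The three kinds of rules become
$$q'(x)\leftharpoonup q(x),\qquad q'(\gamma(x))\leftharpoonup q(x),\qquad q'_\gamma(x)\leftharpoonup q(\gamma(x)).$$

Replace the loop on each accepting final state $q$ by $\mathtt{acc}(x)\leftharpoonup q(x)$, where $\mathtt{acc}$ is a new symbol. Add $\mathtt{acc}(x)\leftharpoonup\mathtt{acc}(\gamma(x))$ for each $\gamma\in\Gamma$. This program is deterministic and can be written in logarithmic space. The datum $q_0(\star)$ rewrites to the goal $\mathtt{acc}(\star)$ exactly when the automaton accepts, and then does so within a fixed polynomial number of steps.

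The space bound is Corollary IV.9. ◂

## VI. Perspectives

Memoization shortens the run of a pushdown automaton by storing its intermediate results. The technique developed here works in the other direction: it stores fewer checkpoints than the classical simulations, and pays for them in time. On LogDCFL it takes $n^{O(\log n/\log\log n)}$ steps. We do not know whether space $o(\log^2 n)$ can be combined with polynomial time.

The saving is limited by Lemma IV.4. Unfolding $k$ levels creates a path of about $b^k$ gates, and every gate on it needs its own interpolation counter. An evaluation method that shared these counters could bring LogDCFL closer to Logspace.

Determinism is used to name a stack by the state that built it, and to recompute the same value each time it is needed. Since some context-free languages are hard for nondeterministic logarithmic space, extending Corollary IV.9 to all context-free languages would improve Savitch's theorem [19]. Unambiguous context-free languages and bounded-error probabilistic pushdown automata are intermediate cases.

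Finally, our evaluator alternates between two ways of passing an argument. The procedure $\mathrm{Call}$ receives a value, whereas $\mathrm{Gate}$ asks for its arguments again whenever it needs them. The second is reminiscent of the geometry of interaction, whose space cost on recursive programs can be high [20]. It would be interesting to know whether the same alternation saves space for higher-order programs.
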